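\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,a4wide,amssymb,mathtools,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H^1}
\newcommand{\E}{\mathcal E}
\newcommand{\Len}{\mathcal L}
\newcommand{\Nm}{\mathcal N}
\newcommand{\Rot}{\mathsf J}
\newcommand{\eps}{\varepsilon}
\newcommand{\sn}{\mathsf s}
\newcommand{\cs}{\mathsf c}
\newcommand{\cB}{\overline B}
\newcommand{\dd}{\mathop{}\!\mathrm d}
\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}
\title[The Mumford--Shah conjecture for almost minimizers]
{The Mumford--Shah conjecture for vector-valued anisotropic almost minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}
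\begin{document}
\begin{abstract}
We prove the planar Mumford--Shah conjecture for maps with any number of
components, for uniformly elliptic anisotropic surface energies, and for
almost minimizers. For every gauge $h$ tending to zero, the discontinuity
set is locally a finite graph whose only vertices are endpoints and triple
junctions. If $\int_0\sqrt{h(r)}\,\dd r/r<\infty$, its arcs are $C^1$ up to
the vertices, and this condition is sharp. In particular, the edge set of an
optimal segmentation of a colour image is a finite union of $C^1$ arcs, up
to the boundary. The proof uses none of the scalar classification or
$\eps$-regularity theorems.
\end{abstract}
\maketitle

\section{Introduction and main result}

Mumford and Shah \cite{MS89} proposed to segment a planar image by minimizing
the sum of a Dirichlet integral, the length of an edge set $K$, and a
fidelity term. They conjectured that an optimal $K$ consists of finitely many
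$C^1$ arcs, with free ends and triple junctions as its only singularities.
The question also arises in situations outside the scalar isotropic theory.
The channels of a colour image share one edge set, the toughness of a brittle
material may depend on the direction of the crack, and perturbations of the
energy turn minimizers into almost minimizers. We prove the conjecture in a
setting that contains all three.

Let $\Omega\subset\R^2$ be open and let $N\geq1$. For a relatively closed,
countably rectifiable set $K\subset\Omega$ with unit tangent $\tau$, and for
$u\in W^{1,2}_{\rm loc}(\Omega\setminus K;\R^N)$, put
\begin{equation}\label{energy}
 \E(u,K;U)=\int_{U\setminus K}|\nabla u|^2\dd x
   +\int_{K\cap U}\phi(x,\tau)\dd\HH ,
\end{equation}
where each $\phi(x,\cdot)$ is a norm.

\subsection*{Background and earlier results}

The established theory concerns $N=1$ and $\phi(x,\tau)=|\tau|$; see
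\cite{AFP,Dav05,DLF}. Bonnet \cite{Bon96} classified the blow-up limits with
connected discontinuity set by means of a monotonicity formula. Further
rigidity theorems are due to Bonnet--David \cite{BD01} and David--L\'eger
\cite{DL02}. David's book \cite{Dav05} develops compactness and regularity
near lines and triple junctions for almost minimizers. Differentiability at a
loose end is known for exact minimizers, by work of Andersson--Mikayelyan
\cite{AM}, De Lellis--Focardi--Ghinassi \cite{DLFG} and De Lellis--Focardi
\cite{DLF}.

Deangelis \cite{Dea26a} recently completed the proof of the interior
conjecture in this case. He excluded bounded components of blow-up limits by
translating a separated compact piece of $K$. A second proof, based on finite
translations, appears in \cite{OAI26}. Both proofs conclude through the
scalar rigidity and regularity theorems just mentioned. The boundary
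behaviour is treated in \cite{DL02,Dav05} for the Neumann condition and in
\cite{Dea26b} for the Dirichlet condition. For the Griffith energy of plane
elasticity, which is not of the form \eqref{energy}, Labourie, Lemenant and
Nahon \cite{LLN26} describe minimizers with connected cracks.

\subsection*{Main result}

Fix $\Lambda\geq2$. Let $\Nm$ be the set of norms $\phi$ on $\R^2$ that are
$C^1$ away from the origin and satisfy, for all unit vectors $e,e'$,
\begin{equation}\label{elliptic}
 \Lambda^{-1}\leq\phi(e)\leq\Lambda,\qquad
 \Lambda^{-1}|e-e'|^2\leq\phi(e')-\nabla\phi(e)\cdot e'\leq\Lambda|e-e'|^2 .
\end{equation}
Every $C^2$ norm whose unit circle has positive curvature belongs to $\Nm$
for some $\Lambda$. A \emph{gauge} is a nondecreasing function
$h\colon[0,\infty)\to[0,\infty)$ with $h(0+)=0$. We assume that
\begin{equation}\label{phi}
 \phi(x,\cdot)\in\Nm,\qquad |\phi(x,e)-\phi(y,e)|\leq h(|x-y|)\quad(|e|=1).
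\end{equation}
A pair $(u,K)$ is \emph{admissible} if its energy is locally finite, and
\emph{reduced} if $K$ has positive length in every disc centred on $K$. A
\emph{competitor} in a closed disc is an admissible pair that coincides with
$(u,K)$ outside that disc. An admissible pair is an \emph{almost minimizer
with gauge $h$} if
\[
 \E(u,K;\cB_r(x))\leq\E(w,L;\cB_r(x))+rh(r)
\]
for every $\cB_r(x)\subset\Omega$ and every competitor $(w,L)$ in it.

\begin{theorem}[Planar regularity]\label{main}
Let $N\geq1$, assume \eqref{phi}, and let $(u,K)$ be a reduced almost
minimizer of \eqref{energy} with gauge $h$.
\begin{enumerate}
\item For every $x\in K$ there are $r>0$ and $m\in\{1,2,3\}$ such that
$K\cap\cB_r(x)$ is the union of $m$ rectifiable simple arcs joining $x$ to
$\partial B_r(x)$ and meeting only at $x$. The points with $m\neq2$ form a
locally finite subset of $\Omega$.
\item If
\begin{equation}\label{dini}
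 \int_0^1\sqrt{h(r)}\,\frac{\dd r}{r}<\infty,
\end{equation}
then the arclength parametrizations of these arcs are $C^1$ up to and
including $x$. Their outward unit tangents $\tau_i$ at $x$ satisfy
\[
 \sum_{i=1}^m\nabla_\tau\phi(x,\tau_i)=0\quad(m=2,3),\qquad
 \nabla_\tau\phi(x,\tau_1)\parallel\tau_1\quad(m=1).
\]
\end{enumerate}
\end{theorem}

For $m=2$ the balance condition says that $\tau_2=-\tau_1$. For $m=3$ and
the Euclidean norm it prescribes angles of $120^\circ$. To our knowledge the
theorem is new for exact minimizers as soon as $N\geq2$ or the norm is not
Euclidean. For almost minimizers, the conclusion of (ii) at endpoints appears
to be new even in the scalar isotropic case. Condition \eqref{dini} cannot be
weakened.

\begin{proposition}[Sharpness]\label{sharp}
Let $h$ be a concave gauge for which \eqref{dini} fails. For $N=1$ and the
Euclidean norm, there is a reduced almost minimizer $(u,K)$ in $B_1$ with
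gauge $h$ such that $0\in K$ and $K$ has no tangent at $0$.
\end{proposition}

Given $\lambda\geq0$ and $g\in L^\infty(\Omega;\R^N)$, the classical
functional is
\[
 \mathcal M(u,K;U)=\int_{U\setminus K}\bigl(|\nabla u|^2+\lambda|u-g|^2\bigr)
 \dd x+\HH(K\cap U).
\]

\begin{corollary}[Multichannel images]\label{images}
Let $N\geq1$ and let $(u,K)$ be reduced, with locally finite energy
$\mathcal M$.
\begin{enumerate}
\item If no compactly supported modification lowers $\mathcal M$, then both
conclusions of Theorem~\ref{main} hold.
\item Let $\Omega$ be a bounded $C^{1,\alpha}$ domain, let $\lambda>0$, and
let $(u,K)$ minimize $\mathcal M(\cdot\,;\Omega)$ without boundary
conditions. Then $\overline K$ is a finite union of $C^1$ arcs. Each point of
$\overline K\cap\partial\Omega$ is an endpoint of exactly one arc, which
meets $\partial\Omega$ orthogonally.
\end{enumerate}
\end{corollary}

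The case $N=1$ of part (i) is \cite[Theorem~1.1]{Dea26a}.

\subsection*{Outline of the proof}

Section~\ref{sec:limits} introduces the limits of rescaled almost minimizers.
We do not prove that these limits are minimizing. Every comparison is made
along the approximating sequence instead.

Section~\ref{sec:class} classifies the limits. To exclude bounded components
we use the translations of \cite{Dea26a}, in the finite form of \cite{OAI26}.
We add dilations, and we vary the jump by multiples of itself. The argument
then needs no regular arcs, no connectedness of the complement and no earlier
classification. We next show that the harmonic conjugate of $u$ is constant
on the whole limit set. Bonnet's monotonicity formula therefore applies, and
every limit is a line, a triod, or a connected set asymptotic to a crack tip.

In Section~\ref{sec:structure} we deduce Theorem~\ref{main}(i). A general
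gauge gives no almost monotone quantity. The energy density nevertheless
converges at every point, because the densities of crack tips are critical
values of $\phi$ on the circle, and these form a null set.

Section~\ref{sec:C1} proves differentiability. As in \cite{AM,DLFG}, the
treatment of endpoints rests on a linearization about the crack tip together
with a balance law. We replace their spectral analysis by a direct energy
estimate, whose error term is exactly of order $\sqrt h$.
Section~\ref{sec:last} proves Proposition~\ref{sharp} and
Corollary~\ref{images}.

\section{Reduction to global limits}\label{sec:limits}

Constants $c,C$ depend only on $\Lambda$ and $N$ unless we say otherwise. We
identify $\R^2$ with $\mathbb C$, write $\Rot$ for the rotation by $\pi/2$,
and put $n=x/|x|$. A \emph{continuum} is a compact connected set with more
than one point. Continua of finite length are rectifiable and arcwise
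connected. We also use that a bounded function with square integrable
gradient off a closed set $K$ of finite length is in $SBV$, with singular
derivative bounded by its oscillation times $\HH|_K$
\cite[Proposition~4.4]{AFP}.

The class $\Nm$ is compact in $C^1$ of the unit circle. For $\phi\in\Nm$ let
$\Len_\phi(A)=\int_A\phi(\tau)\dd\HH$, and let $\E_\phi$ be the corresponding
energy. If $\gamma$ is an oriented arc from $a$ to $b$ and $e=(b-a)/|b-a|$,
then \eqref{elliptic} gives
\begin{equation}\label{tilt}
 \Len_\phi(\gamma)-\phi(b-a)\geq\Lambda^{-1}\int_\gamma|\tau-e|^2\dd\HH .
\end{equation}
We write $d(x,r)=r^{-1}\int_{B_r(x)}|\nabla u|^2$.

A reduced pair is \emph{$\eps$-minimal} in a disc $B$, for $\phi\in\Nm$, if
no competitor in a disc $\cB_r(x)\subset B$ lowers $\E_\phi$ by more than
$\eps r$. This property is preserved by the rescaling
$(u,K)\mapsto(r^{-1/2}u(x+r\,\cdot),(K-x)/r)$. Replacing $K\cap B_r(x)$ by
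the circle, and $u$ by $0$ inside it, bounds the energy in $B_r(x)$ by $Cr$
when $\eps\leq1$ or $h(r)\leq1$. Consequently the pair in Theorem~\ref{main}
is $Ch(r)$-minimal in $B_r(x)$ for the norm $\phi(x,\cdot)$, when $r$ is
small.

The next lemma is a planar version of the density bound of \cite{DGCL}.

\begin{lemma}\label{density}
There is $\eps_0>0$ such that, if $(u,K)$ is $\eps_0$-minimal in $B$,
$x\in K$ and $\cB_r(x)\subset B$, then $\HH(K\cap B_r(x))\geq cr$.
\end{lemma}

\begin{proof}
Put $E(x,r)=r^{-1}\E_\phi(u,K;B_r(x))$. Consider any disc in $B$, say $B_r$,
and write $d=d(0,r)$ and $\ell=r^{-1}\HH(K\cap B_r)$. If $\ell$ is small,
Fubini's theorem and the maximal inequality give $s\in(r/2,r)$ with
\[
 K\cap\partial B_s=\varnothing,\qquad\int_{\partial B_s}|\nabla u|^2\leq Cd,
 \qquad\HH(K\cap B_s\setminus B_{s-t})\leq C\ell t\quad(0<t<s).
\]
The harmonic extension $w$ of $u|_{\partial B_s}$ has oscillation at most
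$C\sqrt{dr}$, and $|\nabla w(y)|\leq C\sqrt d\,(s-|y|)^{-1/2}$. Truncate each
component of $u$ in $B_s$ to the range of its boundary values, and call the
result $\bar u$. Almost minimality gives
$\int|\nabla u-\nabla\bar u|^2\leq\eps_0r$. Integration by parts gives
\[
 \Bigl|\int_{B_s}\nabla w:(\nabla\bar u-\nabla w)\Bigr|
 \leq C\sqrt{dr}\int_{K\cap B_s}|\nabla w|\dd\HH\leq C\ell dr .
\]
Comparison with $(w,K\setminus B_s)$ therefore yields
$\int_{B_s}|\nabla\bar u-\nabla w|^2+\Len_\phi(K\cap B_s)\leq\eps_0r+C\ell dr$.
Hence, for $\vartheta\leq1/4$,
\begin{equation}\label{decay0}
 E(0,\vartheta r)\leq C\vartheta E(0,r)
   +C\vartheta^{-1}\bigl(\ell E(0,r)+\eps_0\bigr).
\end{equation}
Choose $\vartheta$, then $\delta$, then $\eps_0$ small. Then
$E(y,\rho)\leq\delta$ implies $E(y,\vartheta\rho)\leq\delta$. If
$E(x,r)\leq\delta/2$, it follows that $K$ has lower density less than $1$ at
every point of $B_{r/2}(x)$. Being rectifiable, $K$ then has zero length in
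that disc. So $E(x,\rho)>\delta/2$ for $x\in K$ and all $\rho\leq r$. Now use
\eqref{decay0} again, with $E(x,r)\leq C$ and with smaller $\vartheta$ and
$\eps_0$. It forces $\ell\geq c$.
\end{proof}

The following duality is standard in planar fracture mechanics; see
\cite{DMT02}. Values of Sobolev functions on continua are understood
quasi-everywhere.

\begin{lemma}[Harmonic replacement]\label{replace}
Let $(u,K)$ be $\eps$-minimal in a disc containing $\cB$, where $B=B_r(x)$.
Let $L\supset K$ be closed and rectifiable, with $L=K$ outside $\cB$. Let
$\tilde u$ minimize the Dirichlet integral among the functions that are
$W^{1,2}_{\rm loc}$ off $L$ and equal to $u$ outside $B$. Then
\[
 \int_B|\nabla u-\nabla\tilde u|^2\leq\eps r+\Lambda\HH(L\setminus K).
\]
Moreover $\nabla\tilde u=\Rot\nabla\tilde v$ in $B$, where the
\emph{conjugate} $\tilde v\in W^{1,2}(B;\R^N)$ is harmonic off $L$ and
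constant on every continuum $\Gamma\subset L\cap B$.
\end{lemma}

\begin{proof}
The gradients of the admissible variations form a closed subspace of $L^2$.
So $\tilde u$ exists, and the estimate follows from orthogonality. The field
$\nabla\tilde u$ is divergence free in $B$, which gives $\tilde v$.

For the last assertion we may take $N=1$. Let $\sigma\in L^2(B;\R^2)$ be
orthogonal to $\Rot\nabla f$ for every smooth $f$ that is constant near
$\Gamma$. Extended by zero, $\sigma$ is curl free off $\Gamma$. It has no
circulation along Jordan curves that miss $\Gamma$, because $\Gamma$ lies on
one side of such a curve. Thus $\sigma$ is the gradient of an admissible
variation, and $\sigma\perp\nabla\tilde u$. Hence $\tilde v$ is a $W^{1,2}$
limit of such functions $f$.
\end{proof}

We use the following consequence of \v Sver\'ak's theorem \cite{Sve93}.
\begin{enumerate}[label=\textup{(S)}]
\item If $f_j$ vanishes on a continuum $\Gamma_j$, the $\Gamma_j$ converge in
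Hausdorff distance to a continuum $\Gamma\subset B$, and $\nabla f_j$ is
bounded in $L^2(B)$, then $f_j$ is bounded in $W^{1,2}(B)$ and its weak
limits vanish on $\Gamma$.
\end{enumerate}

A \emph{crack tip} is a half-line $K=[0,\infty)e$ together with a function
$v=\xi\sqrt r\sin(\psi/2)$. Here $\xi\in\R^N\setminus\{0\}$, and
$\psi\in(0,2\pi)$ is the angle measured from $e$.

\begin{lemma}[Bonnet \cite{Bon96}]\label{mono}
Let $v\in W^{1,2}(B_R;\R^N)$ vanish on a closed set $K$ and be harmonic off
$K$. Then
\begin{equation}\label{cacc}
 \int\eta|\nabla v|^2=\frac12\int|v|^2\Delta\eta\qquad(\eta\in C_c^\infty(B_R)).
\end{equation}
Suppose that $K$ meets $\partial B_r$ for all $r<R$, and put
$D(r)=\int_{B_r}|\nabla v|^2$. Then $D(r)/r$ is nondecreasing. If it is a
positive constant, then $(K,v)$ is a crack tip in $B_R$ and the constant is
$\pi|\xi|^2/2$. If no arc of $\partial B_r\setminus K$ is longer than
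$3\pi r/2$, for all $r<R$, then $D(r)/r^{4/3}$ is nondecreasing.
\end{lemma}

\begin{proof}
Testing the equation with $\eta v$ gives \eqref{cacc}, and also
$D(r)=\int_{\partial B_r}v\cdot\partial_nv$ for almost every $r$. Suppose
that the arcs of $\partial B_r\setminus K$ have length at most $\alpha\pi r$.
Wirtinger's inequality then gives $D(r)\leq\frac{\alpha r}2D'(r)$. Take
$\alpha=2$ or $\alpha=3/2$. Equality for $\alpha=2$ forces
$v=2r\partial_nv$, and forces $v$ to be a first Dirichlet eigenfunction on
the punctured circle. Then $K$ is the radius on which $v$ vanishes.
\end{proof}

Let $(u_j,K_j)$ be $\eps_j$-minimal in $B_{2R_j}$ for $\phi_j\in\Nm$, where
$\eps_j\to0$ and $R_j\to\infty$. Assume that $K_j$ meets a fixed disc. Along
a subsequence, $\phi_j\to\phi$ and
\[
 K_j\to K\ \text{locally in Hausdorff distance},\qquad
 \nabla u_j\rightharpoonup\Rot\nabla v,\qquad
 \phi_j(\tau)\HH|_{K_j}\rightharpoonup\mu .
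\]
The weak limit of the gradients has this form by Lemma~\ref{replace}. We call
$(K,v,\mu)$ a \emph{limit}, and we call it \emph{elementary} if $\nabla v=0$.
For a limit, $d(x,r)$ is computed with $\nabla v$. Since $d(x,r)\leq C$, the
function $v$ is H\"older continuous. It is harmonic off $K$. By
Lemma~\ref{density}, $K$ is Ahlfors regular and
$c\HH|_K\leq\mu\leq C\HH|_K$.

Rescalings of limits are limits. By a diagonal argument, the limits with
$0\in K$ form a sequentially compact class. In particular, blow-ups and
blow-downs of limits at points of $K$ are limits.

Decreasing $R_j$, we may assume that $\eps_jR_j\to0$. Replacing $u_j$ by its
harmonic replacement in $B_{R_j}$, with $L=K_j$, then leaves the limit
unchanged. We call the resulting sequence \emph{prepared}. Its gradients
converge smoothly on compact subsets of $\R^2\setminus K$, and
\begin{equation}\label{almost}
 \text{no competitor in $\cB_{R_j}$ lowers its energy by more than $o(1)$.}
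\end{equation}

\section{Compact homotheties and global classification}\label{sec:class}

\subsection{Exclusion of bounded components}

\begin{proposition}\label{nobounded}
For every limit, all connected components of $K$ are unbounded.
\end{proposition}

\begin{proof}
A closed set with a bounded component has a nonempty compact relatively open
subset \cite[Lemma~3.3]{Dea26a}. So if the claim fails, there is a smooth
Jordan domain $U$ with $K\cap\partial U=\varnothing$ and
$K\cap U\neq\varnothing$. Take a prepared sequence and put $S_j=K_j\cap U$.
Constants in this proof may depend on $U$.

\subsubsection*{Splitting the function}
Choose a closed collar of $\partial U$ that misses $K$. Let
$\chi\in C_c^\infty(U)$ equal $1$ in $U$ outside the collar. After
subtracting constants, $u_j$ converges smoothly on the collar. Truncating
$u_j$ in $U$ does not increase its Dirichlet integral, so by minimality it
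does not change the gradient. We may thus assume that $|u_j|\leq C$ in $U$.

The function $2\nabla u_j\nabla\chi+u_j\Delta\chi$ is smooth and supported in
the collar. Its integral is $\int\nabla u_j\nabla\chi=0$. Its Newtonian
potential $p_j$ therefore satisfies $|p_j|\leq C(1+|x|)^{-1}$ and
$|\nabla p_j|\leq C(1+|x|)^{-2}$. Write $u_j=z_j+w_j$, where
\[
 z_j=\chi u_j-p_j,\qquad w_j=(1-\chi)u_j+p_j .
\]
Then $z_j$ is bounded and jumps only on $S_j$. The function $w_j$ is harmonic
near $\overline U$, where it converges smoothly to some $w$. The field
$\nabla w_j$ is divergence free in $B_{R_j}$.

Let $g(x)=\lambda x+a$ be a homothety close to the identity. Let $\zeta$ be a
fixed linear combination of $z_j$ and of a function $\eta z_j^me_k$, where
$\eta\in C_c^\infty(U)$, $z_j^m$ is a component of $z_j$, and $e_k$ is a
basis vector of $\R^N$. Let $\kappa_j$ be a standard cutoff between
$B_{R_j/2}$ and $B_{R_j}$. We use the competitor
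\[
 w_j+\kappa_j\,\zeta\circ g^{-1}+(1-\kappa_j)z_j,\qquad
 (K_j\setminus S_j)\cup g(S_j).
\]
Denote by $D^s$ the singular part of the derivative. Since $\nabla w_j$ is
divergence free,
\[
 \int\nabla w_j:\nabla(\kappa_j\,\zeta\circ g^{-1})
 =-\lambda\int\nabla w_j(g(x)):\dd D^s\zeta(x).
\]
The Dirichlet integral is invariant under homotheties, and the cutoff changes
that of $\zeta\circ g^{-1}$ by $o(1)$. So \eqref{almost} gives
$\mathcal F_j(g,\zeta)\geq\mathcal F_j(\mathrm{id},z_j)-o(1)$, where
\[
 \mathcal F_j(g,\zeta)=\lambda\Len_{\phi_j}(S_j)+\int_{\R^2}|\nabla\zeta|^2
   -2\lambda\int\nabla w_j(g(x)):\dd D^s\zeta(x).
\]
Along a subsequence, $\Len_{\phi_j}(S_j)\to\ell>0$,
$\int|\nabla z_j|^2\to I$ and $D^sz_j\rightharpoonup\Theta$. The measure
$\Theta$ has no atoms, because $|\Theta|\leq C\mu$. Put
$W(g)=\lambda\int\nabla w(g(x)):\dd\Theta(x)$. Taking $\zeta=sz_j$ gives
\begin{equation}\label{homothety}
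 \lambda\ell+s^2I-2sW(g)\geq\ell+I-2W(\mathrm{id})\qquad(s\in\R).
\end{equation}
The choice $g=\mathrm{id}$ shows that $W(\mathrm{id})=I$. The choice $s=0$,
$\lambda<1$ then shows that $I>0$. In particular some row $\Theta^m$ of
$\Theta$ is nonzero.

\subsubsection*{Translations}
For $g_a(x)=x+a$, the function $a\mapsto W(g_a)$ is harmonic. By
\eqref{homothety} it has a local maximum at $0$, so it is constant near $0$.
Hence $\mathcal F_j(g_a,z_j)=\mathcal F_j(\mathrm{id},z_j)+o(1)$. It follows
that the first variation of $\mathcal F_j(g_a,\cdot)$ at $z_j$, in the
direction $\eta z_j^me_k$, tends to zero. Subtracting the same relation for
$a=0$, we obtain
\[
 \int\eta(x)\bigl(\nabla w^k(x+a)-\nabla w^k(x)\bigr)\cdot\dd\Theta^m(x)=0
\]
for all $\eta$, all $k$ and all small $a$. Thus $D^2w^k\,\Theta^m=0$. The
Hessian of a planar harmonic function is invertible wherever it is nonzero.
So $D^2w^k$ vanishes $|\Theta^m|$-almost everywhere, and hence on an
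uncountable set. Since $\partial_z^2w^k$ is holomorphic, $w$ is affine in $U$.

\subsubsection*{Dilations}
We now have $W(g)=\lambda I$. With $s=\lambda$, inequality \eqref{homothety}
says that $\lambda\mapsto\lambda\ell-\lambda^2I$ has a local minimum at $1$.
This is impossible, since $I>0$.
\end{proof}

\subsection{Closing the gaps}

\begin{lemma}\label{compare}
Consider an elementary limit and a prepared sequence. Let $B$ be a disc such
that $P=K\cap\partial B$ is finite. Let $L\subset\cB$ be compact and
rectifiable, with $L\cap\partial B=P$. Then $\mu(B)\leq\Len_\phi(L)$ in each
of the following cases:
\begin{enumerate}
\item points of $P$ in the same component of $K\cap\cB$ lie in the same
component of $L$;
\item the oscillation of $u_j$ on each compact subset of
$\partial B\setminus P$ tends to zero.
\end{enumerate}
\end{lemma}

\begin{proof}
A compact subset of $\cB$ separates two points of $\partial B$ in $\cB$ if and
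only if one of its components meets both arcs between them. In case (i), two
arcs of $\partial B\setminus P$ that are not separated by $L$ therefore lie
in one component of $\R^2\setminus K$, where $\nabla u_j\to0$. So in both
cases each component $O$ of $\cB\setminus L$ has constants $c_{j,O}$ such
that $u_j-c_{j,O}\to0$ smoothly near compact subsets of $O\cap\partial B$.

Replace $K_j\cap\cB$ by $L$. In $O$, replace $u_j$ by
$c_{j,O}+\omega(u_j-c_{j,O})$, where $\omega$ is a cutoff equal to $1$ on
$\partial B$ and supported in a very thin collar. Finally, add the circles
$\partial B_\delta(p)$, $p\in P$, and put the function equal to $0$ inside
them. The new energy in the modified region is at most
$\Len_\phi(L)+C\delta\,\#P+o(1)$. Apply \eqref{almost} and let $\delta\to0$.
\end{proof}

In the next proof we fill holes by level sets. This is a familiar device; see
\cite{Dav05,FL03}.

\begin{lemma}\label{gaps}
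Every limit has the following properties.
\begin{enumerate}
\item $K$ is rectifiable and $\mu=\phi(\tau)\HH|_K$.
\item For every rectifiable simple arc $\Gamma\subset K$ there are continua
$\Gamma_j\to\Gamma$ that contain its endpoints and satisfy
$\HH(\Gamma_j\setminus K_j)\to0$.
\item $v$ is constant on $K$.
\item If $K$ coincides with a line in an open set $O$, then
$\int_{K_j}f(x,\tau)\dd\HH\to\int_Kf(x,\tau)\dd\HH$ for every
$f\in C_c(O\times S^1)$ that is even in $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{nobounded}, each point of $K\cap B_R$ lies in a component
of $K\cap\cB_{2R}$ that reaches $\partial B_{2R}$. There are finitely many
such components, each of finite length. So $K$ is rectifiable, and each of
its points is joined to every large circle by an arc in $K$. For almost every
$x\in K$, the rescalings of $(K,v,\mu)$ at $x$ converge to an elementary
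limit whose set is the line $\R\tau(x)$. Its measure is length multiplied by
the density $\mu_x$ of $\mu$ at $x$. Call such points \emph{good}.

Let $x$ be good and $\delta>0$. We claim the following for every small $r$.
\begin{enumerate}[label=$(*)$]
\item For all large $j$ there is a continuum that contains $x\pm r\tau(x)$,
lies within $\delta r$ of the segment between these points, and has length at
most $\delta r$ outside $K_j$.
\end{enumerate}
If this fails, a diagonal argument gives a prepared sequence with elementary
limit $K=\R\times\{0\}$ for which no such continuum exists with $x=0$ and
$r=1$. There are constants $c_j^\pm$ with $u_j-c_j^\pm\to0$ locally uniformly
in the two open half-planes. If $c_j^+-c_j^-\to0$, then
Lemma~\ref{compare}(ii) with $L=P$ gives $\mu(B_1)=0$, which is false. So,
along a subsequence, some component $k$ satisfies
$|c_j^{+,k}-c_j^{-,k}|\geq c_0>0$.

On $Q=[-1,1]\times[-\rho,\rho]$ we have $\int_Q|\nabla u_j|\leq C\sqrt\rho$.
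The coarea formula gives a level $t_j$, in the middle third between
$c_j^{-,k}$ and $c_j^{+,k}$, such that $\{u_j^k=t_j\}\cap Q\setminus K_j$ has
length at most $C\sqrt\rho/c_0$. The compact set
$Q\cap(K_j\cup\{u_j^k=t_j\})$ separates the horizontal sides of $Q$. It
therefore contains a continuum joining the vertical sides. Adding these sides
and taking $\rho$ small, we reach a contradiction. This proves $(*)$.

(i) Property $(*)$ and \eqref{tilt} give $\mu_x\geq\phi(\tau(x))$.
Lemma~\ref{compare}(i), applied to the blow-up at $x$ with $L$ a diameter,
gives the opposite inequality.

(ii) Let $\gamma$ parametrize $\Gamma$ by arclength. By Vitali's theorem, all
but length $\delta$ of its domain is covered by finitely many disjoint
intervals $[s_i-r_i,s_i+r_i]$ with the following properties: $r_i\leq\delta$;
property $(*)$ holds at $\gamma(s_i)$ with radius $r_i$ and
$\tau=\gamma'(s_i)$; and $\gamma(s_i\pm r_i)$ lies within $\delta r_i$ of
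$\gamma(s_i)\pm r_i\gamma'(s_i)$. Join the continua from $(*)$ to the
uncovered parts of $\Gamma$ by segments, and let $\delta\to0$ slowly with $j$.

(iii) Apply Lemma~\ref{replace} to the original sequence, with
$L=K_j\cup\Gamma_j$, in a disc containing $\Gamma$. The conjugates are
constant on $\Gamma_j$, and their gradients converge weakly to $\nabla v$. By
(S), $v$ is constant on $\Gamma$.

Now let $x,y\in K\cap B_\rho$. Join them to $\partial B_R$ by arcs
$\Gamma^1,\Gamma^2\subset K$. Repeat the argument in a larger disc with the
continuum $\Gamma^1_j\cup[x,y]\cup\Gamma^2_j$. In the limit we obtain a
function $\tilde v$ that is constant on $\Gamma^1\cup\Gamma^2$ and satisfies
$\int_{B_R}|\nabla\tilde v-\nabla v|^2\leq\Lambda|x-y|$. On almost every
circle $\partial B_s$ with $\rho<s<R$, the oscillation of $\tilde v-v$ is at
least $|v(x)-v(y)|$. Therefore
\[
 |v(x)-v(y)|^2\log(R/\rho)\leq2\pi\Lambda|x-y| .
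\]
Letting $R\to\infty$ gives $v(x)=v(y)$.

(iv) Let $[a,b]\subset K\cap O$ have direction $e$. By (ii) there are arcs
$\gamma_j$ from $a$ to $b$ that converge to $[a,b]$ and lie in $K_j$ up to
length $o(1)$. By (i),
$\limsup\Len_{\phi_j}(\gamma_j)\leq\mu([a,b])=\phi(b-a)$. So \eqref{tilt}
gives $\int_{\gamma_j}|\tau-e|^2\to0$, and $\gamma_j$ carries all but $o(1)$
of the length of $K_j$ near each compact subset of the open segment.
\end{proof}

\subsection{Classification}

From now on we normalize $v=0$ on $K$. A \emph{triod} is a union of three
half-lines from one point whose unit directions satisfy
$\sum_i\nabla\phi(e_i)=0$.

\begin{theorem}[Classification of limits]\label{class}
For every limit, $K$ is connected. If the limit is elementary, $K$ is a line
or a triod. Otherwise every blow-down is a crack tip.
\end{theorem}

\begin{proof}
Assume that $0\in K$, and suppose first that the limit is elementary. Let $B$
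be a disc with $P=K\cap\partial B$ finite. Each component of $K\cap\cB$ meets
$P$ and contains a finite tree spanning its points in $P$. Replace the
component by this tree, and straighten the edges. By Lemmas~\ref{compare}(i)
and \ref{gaps}(i), this cannot decrease $\Len_\phi$. Since $\phi$ is strictly
convex, $K$ is thus a locally finite forest with straight edges and no leaves.

If such a forest has $k$ components or $k$ branch points, it contains $k$
disjoint paths to infinity. The bound $\HH(K\cap B_R)\leq CR$ then gives
$k\leq C$. Outside a large disc, $K$ therefore consists of $m\geq2$
half-lines. Let $e_i$ be their unit directions, and put
$p_i=\nabla\phi(e_i)$.

Apply Lemma~\ref{compare}(i) in $B_R$ to two trees. The first joins all
points of $P$ to $Ry$, where $|y|<1$. The second joins two of them to $Ry$,
and joins $Ry$ and the remaining ones to $0$. Divide by $R$, let
$R\to\infty$, and expand for small $y$. This gives
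\[
 \sum_ip_i=0,\qquad(p_i+p_k)\cdot y\leq\phi(y)\quad(i\neq k,\ y\in\R^2).
\]
We finish as in Lawlor--Morgan \cite{LM94}; see also \cite{Alf91}. Taking
$y=e_i$ gives $p_k\cdot e_i\leq0$. Equality would make $p_i+p_k$ a
subgradient of $\phi$ at $e_i$, and hence $p_k=0$. So
\begin{equation}\label{obtuse}
 p_k\cdot e_i<0\qquad(i\neq k).
\end{equation}
The matrix $(p_k\cdot e_i)_{i,k}$ has zero row sums and negative off-diagonal
entries. Looking at the largest entry of a vector in its kernel shows that
the kernel consists of the constant vectors. Its rank is therefore $m-1$, and
so $m-1\leq2$. Thus $K$ is a line or a triod.

Suppose now that the limit is not elementary. By Lemma~\ref{mono}, $d(0,r)$
increases to a number $d_\infty>0$. The rescaled functions
$R^{-1/2}v(R\,\cdot)$ converge locally uniformly along a sequence
$R\to\infty$. By \eqref{cacc} their energies converge as well. So each
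blow-down has $d(0,\cdot)\equiv d_\infty$ and is a crack tip, with direction
$e$, say. Lemma~\ref{gaps}(i), applied to the blow-down, gives
$\mu(\cB_R)\leq(\phi(e)+o(1))R$ along this sequence. Each component of $K$
contains an arc from a fixed point to a point $R(e+o(1))$ of $\partial B_R$,
and so contributes at least $(\phi(e)-o(1))R$. Hence there is only one
component.
\end{proof}

The \emph{model cones} are the half-lines, lines and triods with vertex at
the origin, for all $\phi\in\Nm$. Inequality \eqref{obtuse} holds for every
triod, since there $p_i+p_k=-p_l$. It shows that the three directions are
distinct and lie in no closed half-plane. So the triods form a compact
family, and each of their sectors has opening less than $\pi$.

\section{The local structure of the discontinuity set}\label{sec:structure}

\subsection{Consequences of connectedness}

\begin{lemma}\label{local}
There are $\eps_1>0$ and $C_1\geq1$ such that, if $x\in K$ and $(u,K)$ is
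$\eps_1$-minimal in $B_{2C_1r}(x)$, then $K\cap\cB_r(x)$ lies in a single
component of $K\cap\cB_{C_1r}(x)$. Moreover, in the definition of a limit,
$\nabla u_j\to\Rot\nabla v$ strongly in $L^2_{\rm loc}$.
\end{lemma}

\begin{proof}
Suppose that the first claim fails with $x=0$, $r=1$, $\eps_j\to0$ and
$C_j\to\infty$. Then $K_j\cap\cB_{C_j}$ splits into disjoint compact sets
$A_j$ and $A_j'$, both meeting $\cB_1$. Choose $a_j\in A_j\cap B_{C_j}$ and
$a_j'\in A_j'$ minimizing $|a-a'|/(C_j-|a|)$. Put $g_j=|a_j-a_j'|$ and
$\rho_j=C_j-|a_j|$. Then $g_j/\rho_j\leq2/(C_j-1)$, and the distance from
$A_j\cap B_{\rho_j/2}(a_j)$ to $A_j'$ is at least $g_j/2$. Rescaling at $a_j$
by $g_j$ produces a disconnected limit, contrary to Theorem~\ref{class}.

For the second claim, fix $R$ and take harmonic replacements in a much larger
disc. By the first claim, their conjugates can be normalized to vanish on a
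continuum containing $K_j\cap\cB_R$. By (S) they converge weakly to $v$.
Identity \eqref{cacc} then gives convergence of the energies.
\end{proof}

Let $b\colon(0,\infty)\to\R^2$ be continuous and compactly supported, with
$|b|\leq1/2$. The map $x\mapsto x+\int_{|x|}^\infty b$ is a diffeomorphism
with differential $I-b\otimes n$. By the change of variables formula and
\eqref{elliptic}, transporting a pair by this map increases $\E_\phi$ by at
most
\begin{multline}\label{variation}
 -\int b\cdot\Bigl(|\nabla u|^2n-2\sum_k\partial_nu^k\,\nabla u^k\Bigr)\dd x
 -\int_Kb\cdot\nabla\phi(\tau)\,(n\cdot\tau)\dd\HH\\
 +C\int|b|^2|\nabla u|^2\dd x+C\int_K|b|^2\dd\HH ,
\end{multline}
where $b=b(|x|)$. Let $\partial_\sigma$ be the derivative in the direction
$\Rot n$. If $\nabla u=\Rot\nabla v$, then
$\partial_nv+i\partial_\sigma v=\partial_\sigma u-i\partial_nu$. The bracket
in \eqref{variation} then equals
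\begin{equation}\label{stress}
 (\partial_nv+i\partial_\sigma v)^2\,n,\qquad\text{where }
 Z^2:=\sum_k(Z^k)^2\text{ for }Z\in\mathbb C^N .
\end{equation}

\begin{lemma}\label{force}
If a limit is a crack tip with direction $e$, and $d_0=\pi|\xi|^2/2$, then
$\nabla\phi(e)=d_0e$. In particular, $d_0=\phi(e)$ is a critical value of
$\vartheta\mapsto\phi(e^{i\vartheta})$.
\end{lemma}

\begin{proof}
Apply \eqref{variation} to $(u_j,K_j)$ with $tb$ in place of $b$. Let
$j\to\infty$ and then $t\to0^\pm$. The linear term must tend to zero. It
passes to the limit by Lemmas~\ref{local} and \ref{gaps}(iv). For a crack
tip, the integral of \eqref{stress} over every circle centred at $0$ is
$-d_0e$.
\end{proof}

We say that two sets are \emph{$\delta$-close} in a disc if each point of
either set in that disc lies within $\delta$ of the other set. Let
$\beta(y,s)$ be the infimum of the numbers $\delta$ such that $K$ is
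$\delta s$-close in $B_s(y)$ to a line through $y$. By compactness there is
$\beta_0>0$ such that $\beta(0,1)>\beta_0$ for all model cones other than
lines. By Theorem~\ref{class},
\begin{equation}\label{liouville}
 \text{a limit with $0\in K$ and $\beta(0,R)\leq\beta_0$ for all large $R$
 is an elementary line.}
\end{equation}

\begin{lemma}\label{flat}
For every $\delta\in(0,\beta_0]$ there is $\eps>0$ with the following
property. Let $x\in K$. Suppose that, in $B_{r/\eps}(x)$, the pair is
$\eps$-minimal and $K$ is $\eps r$-close to a line. Then, for all
$y\in K\cap B_r(x)$ and $s\leq r$,
\[
 \beta(y,s)\leq\delta,\qquad d(y,s)\leq\delta,\qquad
 \HH(K\cap B_s(y))\leq(2+\delta)s .
\]
\end{lemma}

\begin{proof}
Suppose that the conclusion fails at points $y_j$, with $r=1$ and
$\eps_j\to0$. Let $s_j$ be a bad radius at $y_j$ that exceeds half the
supremum of the bad radii. Rescale at $y_j$ by $s_j$ and pass to a limit. If
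$s_j\to0$, the limit has $\beta(0,R)\leq\delta$ for $R>2$. If $s_j$ stays
away from $0$, its set is a line by hypothesis. In both cases
\eqref{liouville} applies. By Lemmas~\ref{local} and \ref{gaps}(iv), all
three inequalities then hold at $s_j$ for large $j$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{main}(i)}

From now on $(u,K)$ is the pair in Theorem~\ref{main}. All radii are so small
that Lemma~\ref{local} applies. Blow-ups at $x\in K$ are limits for the norm
$\phi(x,\cdot)$. The use of Sard's theorem in the next lemma is borrowed from
the theory of asymptotic pseudotrajectories \cite{Ben99}.

\begin{lemma}\label{limitd}
At every $x\in K$, the limit $d_0=\lim_{r\to0}d(x,r)$ exists. If $d_0>0$, all
blow-ups at $x$ are crack tips. If $d_0=0$, they are all elementary.
\end{lemma}

\begin{proof}
The critical values of the $C^1$ function
$\vartheta\mapsto\phi(x,e^{i\vartheta})$ form a compact null set. If $d(x,r)$
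has no limit, there is therefore an interval
$[\delta,\delta']\subset(0,\infty)$ without critical values, and there are
radii $r_j<r_j'\to0$ such that
\[
 d(x,r_j)=\delta',\qquad d(x,r_j')=\delta,\qquad
 d(x,\cdot)\leq\delta'\ \text{on }[r_j,r_j'] .
\]
Blow up at the scale $r_j$. By strong convergence the limit has
$d(0,1)=\delta'$, and $d(0,\cdot)$ is nondecreasing by Lemma~\ref{mono}. This
forces $r_j'/r_j\to\infty$, and then $d(0,R)=\delta'$ for all $R\geq1$. By
Lemma~\ref{force}, applied to a blow-down, $\delta'$ is a critical value.
This is a contradiction, so $d_0$ exists. Every blow-up has
$d(0,\cdot)\equiv d_0$, and Lemma~\ref{mono} concludes the proof.
\end{proof}

A \emph{branch point} is a common endpoint of three arcs in $K$ that are
otherwise disjoint.

\begin{lemma}\label{arcs}
There is $\delta_0>0$ with the following property. Let $x\in K$ and
$m\in\{1,2,3\}$. Suppose that, for every $s\leq r$, the set $K-x$ is
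$\delta_0s$-close in $B_{2s}$ to a model cone with $m$ rays, and that
$\HH(K\cap B_s(x))\leq(m+\delta_0)s$.
\begin{enumerate}
\item Every circle $\partial B_s(x)$, $s\leq r$, meets $K$ near each ray. The
radii in $(0,s)$ for which it meets $K$ in more than $m$ points have measure
at most $\delta_0s$.
\item Suppose also that $B_r(x)\setminus\{x\}$ contains no branch point. If
$s<r$ and $\#(K\cap\partial B_s(x))=m$, then $K\cap\cB_s(x)$ consists of $m$
simple arcs from $x$ to the circle, meeting only at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{local} at a scale comparable to $\delta_0s$ along each ray.
We obtain an arc in $K$ that follows the ray, within distance $C\delta_0s$,
from radius $s/5$ to radius $3s/2$. This and the coarea inequality give (i).

For (ii), choose radii $s=s_0>s_1>\cdots$ with $s_{k+1}\in(s_k/4,s_k/2)$,
such that each circle $\partial B_{s_k}(x)$ meets $K$ in exactly $m$ points.
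Between two consecutive circles, the arcs just found contain $m$ disjoint
subarcs joining these points. The subarcs concatenate to $m$ arcs ending at
$x$. Suppose that $y\in K\cap\cB_s(x)$ lies on none of them. By
Lemma~\ref{local}, an arc in $K$ joins $y$ to $x$. It can cross the chosen
circles only on our $m$ arcs, so it first meets them at a point of
$\cB_s(x)\setminus\{x\}$. Since our arcs continue outside $\cB_s(x)$, this is
a branch point, a contradiction.
\end{proof}

Call $x\in K$ \emph{regular} if some blow-up at $x$ is a line. Then
Lemma~\ref{flat} applies at some scale, with $\delta$ as small as we wish. By
\eqref{liouville}, all nearby points of $K$ are regular.
Lemma~\ref{arcs}(i), with $m=2$, gives arbitrarily small circles about each
of them that meet $K$ only twice. So none of them is a branch point, and
Lemma~\ref{arcs}(ii) applies at $x$.

Suppose that $x$ is not regular. A blow-up at $x$ cannot be a triod with
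vertex away from the origin, since a further blow-up would be a line. By
Lemma~\ref{limitd}, either all blow-ups are half-lines from the origin, or
all are triods with vertex at the origin. Put $m=1$ or $m=3$ accordingly. By
Lemma~\ref{gaps}(iv) and the upper density bound,
$\HH(K\cap B_s(x))=(m+o(1))s$. Given $\delta$, there is $\kappa>0$ such that
\begin{equation}\label{whitney}
 \text{Lemma~\ref{flat} applies at $y$ with $r=\kappa|y-x|$, for all
 $y\in K\setminus\{x\}$ close to $x$.}
\end{equation}
These points $y$ are regular, so Lemma~\ref{arcs}(ii) applies at $x$. The
nonregular points form a relatively closed set, and we have just seen that
they are isolated. This proves Theorem~\ref{main}(i). \qed

\section{Differentiability of the arcs}\label{sec:C1}

We now assume \eqref{dini}, and put $H(r)=\int_0^r\sqrt{h(t)}\,\dd t/t$.

\subsection{Regular points and triple junctions}

Suppose that all hypotheses of Lemma~\ref{arcs} hold at $y$ up to the radius
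$r$, with $m=2$ or $m=3$. If $\delta_0$ is small, the arcs of
$\partial B_s(y)\setminus K$ are shorter than $3\pi s/2$. For $\rho\leq r$,
take the harmonic replacement in $B_{2C_1\rho}(y)$. By Lemma~\ref{local} its
conjugate is constant on $K\cap\cB_\rho(y)$. Lemmas~\ref{replace} and
\ref{mono} give
\[
 d(y,\vartheta\rho)\leq4\vartheta^{1/3}d(y,\rho)+C\vartheta^{-1}h(C\rho)
 \qquad(0<\vartheta<1).
\]
Fix $\vartheta$ with $4\vartheta^{1/3}\leq1/4$ and iterate. We find that
$d(y,\rho)\to0$ at a rate depending only on $r$ and $h$, and that
\begin{equation}\label{sum}
 \sum_{k\geq0}\sqrt{d(y,2^{-k}\rho)+h(2^{-k}\rho)}
 \leq C\sqrt{d(y,\rho)}+CH(C\rho).
\end{equation}

Next choose $s\in(\rho/2,\rho)$ with $\#(K\cap\partial B_s(y))=m$ and
$\int_{\partial B_s(y)}|\nabla u|^2\leq Cd(y,\rho)$. Replace $K\cap\cB_s(y)$
by the chord between the two points if $m=2$, and by the three radii to the
three points if $m=3$. On each of the $m$ arcs of the circle, extend $u$ to
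the whole circle by linear interpolation, and then harmonically to the disc.
Use this extension in the adjacent region. The resulting Dirichlet integral
is at most $C\rho\,d(y,\rho)$. Almost minimality and \eqref{tilt} give
\begin{equation}\label{excess}
 \int_{K\cap B_s(y)}|\tau-e|^2\dd\HH\leq C\rho\bigl(d(y,\rho)+h(\rho)\bigr).
\end{equation}
Here $e$ is the direction of the chord if $m=2$. If $m=3$, it is on each arc
the direction of the corresponding radius.

Near a regular point these estimates hold for all $y\in K$, with a common
$r$. Let $\gamma$ be an arclength parametrization of $K$ there. By
\eqref{sum} and \eqref{excess}, the averages of $\gamma'$ over intervals of
length $2^{-k}$ converge uniformly. So $\gamma$ is $C^1$, and $\tau(y)$
differs from the chord direction at scale $\rho$ by at most a constant times
the right side of \eqref{sum}.

Let $x$ be a nonregular point. Combining the last estimate with
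\eqref{whitney}, for arbitrarily small $\delta$, we see that the tangent at
$y$ becomes parallel to $y-x$ as $y\to x$. Each arc issuing from $x$ is
therefore a polar graph
\begin{equation}\label{polar}
 \{x+e^{t+i\theta(t)}:t<t_0\},\qquad\theta\in C^1,\qquad
 \dot\theta(t)\to0\ \text{as }t\to-\infty .
\end{equation}
It is $C^1$ up to $x$ as soon as $\theta$ has a finite limit.

If $m=3$, estimates \eqref{sum} and \eqref{excess} at $y=x$ show that the
directions of the three radii change by summable amounts from one dyadic
scale to the next. So the three functions $\theta$ converge. Their limits are
the directions of a triod, which is the balance condition in
Theorem~\ref{main}(ii).

\subsection{Endpoints}

Let $x=0$ be a point with $m=1$. Write $\phi=\phi(0,\cdot)$, $a=\dot\theta$
and $d_0=\lim_{r\to0}d(0,r)$. By Lemma~\ref{force}, it remains only to prove
that $\theta$ has a finite limit.

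Suppose that it has none. Then there is a bounded open interval $I$ such that
$\theta$ crosses intervals $I+2\pi l$, $l\in\mathbb Z$, infinitely often.
Every angle in $I$ is the direction of a blow-up, so Lemma~\ref{force} gives
\begin{equation}\label{round}
 \nabla\phi(e^{i\vartheta})=d_0e^{i\vartheta}\qquad(\vartheta\in I).
\end{equation}
We use the coordinates $e^{t+i(\theta(t)+\psi)}$, $0<\psi<2\pi$, and write
$\|\cdot\|$ for the norm of $L^2(0,2\pi)$. Define the excess by
\[
 \delta_*(t)^2=a(t)^2+\min_{\xi\in\R^N}
 \bigl\|e^{t/2}(\partial_\sigma u-i\partial_nu)-\tfrac i2\xi e^{-i\psi/2}\bigr\|^2 .
\]
For $T\geq1$ put
\[
 J_k=[-(k+1)T,-kT],\quad J_k^*=J_{k-1}\cup J_k\cup J_{k+1},\quad
 r_k=e^{-(k-1)T},\quad\Delta_k^2=\int_{J_k}\delta_*^2\dd t .
\]
By Lemmas~\ref{local} and \ref{limitd}, $\Delta_k\to0$.

\begin{proposition}\label{three}
There is $C$, independent of $T$, such that the following holds for all
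sufficiently large $k$. If $\theta+\arctan a\in I+2\pi\mathbb Z$ on $J_k^*$,
then
\[
 \Delta_k\leq\frac CT(\Delta_{k-1}+\Delta_k+\Delta_{k+1})+C_T\sqrt{h(5r_k)} .
\]
\end{proposition}

This leads to a contradiction. Fix $T$ with $3C/T\leq1/2$. Consider a time
interval during which $\theta$ crosses the middle third of some $I+2\pi l$,
without leaving it. Let $J_{k_1},\dots,J_{k_2}$ be the intervals that meet
it. If $k_1$ is large, the proposition applies to each of them, because
$a\to0$. Summation gives
\[
 \frac{|I|}3\leq\sqrt T\sum_{k=k_1}^{k_2}\Delta_k
 \leq C_T\Bigl(\Delta_{k_1-1}+\Delta_{k_2+1}+\sum_{k\geq k_1}\sqrt{h(5r_k)}\Bigr).
\]
By \eqref{dini}, the right side tends to zero as $k_1\to\infty$. So
Theorem~\ref{main}(ii) follows from the proposition.

\begin{proof}[Proof of Proposition~\ref{three}]
Throughout, $o(1)$ refers to $k\to\infty$ with $T$ fixed, uniformly on
$J_k^*$. Let $\tilde u$ be the harmonic replacement in $B_{4r_k}$. Let
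$\tilde v$ be its conjugate, normalized to vanish on $K\cap\cB_{3r_k}$. Put
\[
 V(t,\psi)=e^{-t/2}\tilde v,\qquad P=e^{t/2}\partial_n\tilde v
 =V_t+\tfrac12V-aV_\psi .
\]
Then $e^{t/2}\partial_\sigma\tilde v=V_\psi$, and $V=0$ for $\psi=0,2\pi$.
Testing the harmonicity of $\tilde v$ with $e^{-t/2}Z$ gives
\begin{equation}\label{weak}
 \iint P\cdot\bigl(Z_t-\tfrac12Z-aZ_\psi\bigr)+V_\psi\cdot Z_\psi\ \dd\psi\dd t=0
\end{equation}
for every $Z\in W^{1,2}_0(J_k^*\times(0,2\pi);\R^N)$.

\subsubsection*{Uniform smallness}
Write $\sn=\sin(\psi/2)$ and $\cs=\cos(\psi/2)$. Decompose
$V=\xi(t)\sn+W$ with $\int W\sn\dd\psi=0$, so that $\|W\|\leq\|W_\psi\|$. Set
\[
 \omega^2=\|W_t\|^2+\|W_\psi\|^2,\qquad\delta^2=a^2+|\dot\xi|^2+\omega^2 .
\]
Let $y\in K$, with $\log|y|$ within distance $1/2$ of $J_k^*$. By
\eqref{polar}, the last assertion of Lemma~\ref{mono} applies in
$B_{|y|/4}(y)$. It gives
$\int_{B_s(y)}|\nabla\tilde v|^2\leq C|y|^{-1/3}s^{4/3}$ for $s\leq|y|/4$.
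Interior gradient estimates then yield
\[
 |P|^2+|V_\psi|^2\leq C\min(\psi,2\pi-\psi)^{-2/3}.
\]
Away from $K$, the rescalings of $\tilde v$ converge smoothly to crack tips
along subsequences. By dominated convergence,
\begin{equation}\label{small}
 \delta=o(1),\qquad\tfrac\pi2|\xi|^2=d_0+o(1).
\end{equation}
In particular $c\leq|\xi|\leq C$. We have
\begin{equation}\label{Y}
\begin{gathered}
 P=\tfrac12\xi\sn+Y,\qquad
 Y=\dot\xi\sn+W_t+\tfrac12W-\tfrac12a\xi\cs-aW_\psi,\\
 P+iV_\psi=\tfrac i2\xi e^{-i\psi/2}+Y+iW_\psi .
\end{gathered}
\end{equation}
Hence $\delta$ is comparable to the excess $\delta_*$ computed with $\tilde u$
in place of $u$. By Lemma~\ref{replace}, the two excesses differ by at most
$C_T\sqrt{h(5r_k)}$ in $L^2(J_k^*)$.

Let $\eta(t)$ be a cutoff supported in $J_k^*$, with $0\leq\eta\leq1$,
$\eta=1$ on $J_k$ and $|\dot\eta|\leq2/T$. It suffices to prove that
\begin{equation}\label{goal}
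 X:=\int\eta^2\delta^2\dd t\leq C\int\dot\eta^2\delta^2\dd t+C_Th(5r_k).
\end{equation}
We shall use three times the identity
\begin{equation}\label{ode}
 \int\eta^2\bigl(|\dot f|^2+|f|^2\bigr)
 =\int\eta^2|\dot f+f|^2+2\int\eta\dot\eta|f|^2 .
\end{equation}

\subsubsection*{Balance of forces}
The outward tangent of $K$ is $\tau=e^{i\theta}(1+ia)/\sqrt{1+a^2}$. By
\eqref{stress}, the linear part of \eqref{variation} for $(\tilde u,K)$ is
$-\int b\cdot F\dd r$, where $r=e^t$ and
\[
 F=\nabla\phi(\tau)+e^{i\theta}\int_0^{2\pi}(P+iV_\psi)^2e^{i\psi}\dd\psi .
\]
This function is bounded and continuous, and the quadratic part of
\eqref{variation} is at most $C\int|b|^2\dd r$. The transported pair is a
competitor for $(u,K)$ in $\cB_{4r_k}$, and $\tilde u$ has no more energy
than $u$. Choosing $b=c\eta^2F$ with $c$ small, we obtain
\begin{equation}\label{F}
 \int\eta^2|F|^2\dd t\leq C_Th(5r_k).
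\end{equation}
Put $q=\xi\cdot\int W\cs\dd\psi$. Then
$\xi\cdot\int W_t\cs\dd\psi=\dot q+O(\delta^2)$ and
$\xi\cdot\int W_\psi\sn\dd\psi=-q/2$. From \eqref{Y} and \eqref{round},
\begin{align*}
 \operatorname{Im}(e^{-i\theta}F)
 &=d_0a+\xi\cdot\int(Y\cs-W_\psi\sn)\dd\psi+O(\delta^2)\\
 &=\bigl(d_0-\tfrac\pi2|\xi|^2\bigr)a+\dot q+q+O(\delta^2).
\end{align*}
By \eqref{small}, $|\dot q+q|\leq|F|+o(1)\delta$. Define
\[
 \mathcal R=\int\bigl(\eta^2|F|^2+\eta|\dot\eta|\delta^2\bigr)\dd t+\epsilon_kX,
\]
where $\epsilon_k\to0$ dominates all the $o(1)$ terms. Identity \eqref{ode}
gives
\begin{equation}\label{q}
 \int\eta^2(\dot q^2+q^2)\dd t\leq C\mathcal R .
\end{equation}

\subsubsection*{The energy estimate}
Take $Z=\eta^2W$ in \eqref{weak}. Both $W$ and $W_t$ are orthogonal to $\sn$,
and $W_\psi$ is orthogonal to $\cs$. The term $\frac12\xi\sn$ of $P$
contributes $\frac14aq$, and the term $-\frac12a\xi\cs$ contributes
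$-\frac12a(\dot q-\frac12q)$ up to $O(\delta^3)$. Thus
\[
 \int\eta^2\Bigl(\|W_t\|^2+\|W_\psi\|^2-\tfrac14\|W\|^2
   -\tfrac12a(\dot q-q)\Bigr)\dd t
 \leq C\int\bigl(\eta|\dot\eta|\delta^2+\eta^2\delta^3\bigr)\dd t .
\]
Together with \eqref{q} and $\|W\|\leq\|W_\psi\|$, this yields
\begin{equation}\label{omega}
 \int\eta^2\omega^2\dd t\leq C\sqrt{X\mathcal R}+C\mathcal R .
\end{equation}

It remains to estimate $\dot\xi$ and $a$. If $f(\psi)$ is smooth and vanishes
at $0$ and $2\pi$, then \eqref{weak} gives
\[
 \frac{\dd}{\dd t}\int Pf\dd\psi
 =-\frac12\int Pf\dd\psi-a\int Pf'\dd\psi+\int V_\psi f'\dd\psi .
\]
First take $f=\sn$, and put $y=\int Y\sn\dd\psi=\pi\dot\xi+O(\delta^2)$. Here
$\int Pf=\frac\pi2\xi+y$, $\int Pf'=O(\delta)$ and
$\int V_\psi f'=\frac\pi4\xi$. So $\dot y+y=O(\delta^2)$, and \eqref{ode}
gives
\[
 \int\eta^2|\dot\xi|^2\dd t\leq C\mathcal R .
\]
Next take $f=\sin\psi$, and put $p=\int P\sin\psi\dd\psi$. On $(0,2\pi)$,
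\[
 \int\sn\sin\psi=\int\cs\cos\psi=0,\qquad\int\cs\sin\psi=\tfrac83,\qquad
 \int\sn\cos\psi=-\tfrac43 .
\]
Therefore $p=-\frac43a\xi+O(\omega+\delta^2)$ and
$\dot p=-\frac12p+\frac23a\xi+O(\omega+\delta^2)$. It follows that
$\dot p+p=O(\omega+\delta^2)$. Since $|\xi|\geq c$, identity \eqref{ode} gives
\[
 \int\eta^2a^2\dd t\leq C\int\eta^2\omega^2\dd t+C\mathcal R .
\]
Adding the last two estimates to \eqref{omega}, we find
$X\leq C\sqrt{X\mathcal R}+C\mathcal R$, and hence $X\leq C\mathcal R$.
Absorb $\epsilon_kX$, apply Young's inequality to
$\eta|\dot\eta|\delta^2$, and use \eqref{F}. This proves \eqref{goal}.
\end{proof}

\section{Sharpness and the classical functional}\label{sec:last}

\begin{proof}[Proof of Proposition~\ref{sharp}]
We use a double spiral. For small $\kappa>0$ put
\[
 \vartheta(s)=\kappa\int_{\min(|s|,1)}^1\sqrt{h(t)}\,\frac{\dd t}t,\qquad
 \gamma(s)=\int_0^se^{i\vartheta(t)}\dd t\qquad(s\in\R).
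\]
For every interval $J$ of length $\ell$ there is a unit vector $e$ with
\begin{equation}\label{spiral}
 \int_J|\gamma'-e|^2\leq C\kappa^2\ell\,h(\min(\ell,1)).
\end{equation}
For $\ell\geq1$, take $e=1$. Let $\ell<1$. If
$\operatorname{dist}(J,0)\geq\ell$, concavity gives
$|\vartheta'|\leq\kappa\sqrt{h(\ell)}/\ell$ on $J$. Otherwise
$|\vartheta(s)-\vartheta(2\ell)|\leq\kappa\sqrt{2h(\ell)}\log(2\ell/|s|)$ on
$J$. Either bound implies \eqref{spiral}.

For small $\kappa$ it follows that $|\gamma(s)-\gamma(s')|\geq|s-s'|/2$. So
$K=\gamma(\R)$ divides the plane into two regions. Let $u$ equal $0$ on one
and a large constant $M$ on the other.

Let $(w,L)$ be a competitor in $\cB=\cB_r(x)\subset B_1$. We may assume that
$0\leq w\leq M$. Since $w-u$ is supported in $\cB$, the distributional
derivatives satisfy $Du(\cB)=Dw(\cB)$. Hence
\[
 \Bigl|\int_{K\cap\cB}\tau\dd\HH\Bigr|
 \leq\HH(L\cap\cB)+\frac1M\int_{\cB}|\nabla w|
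 \leq\E(w,L;\cB)+\frac{\pi r^2}{4M^2}.
\]
The set $\gamma^{-1}(\cB)$ lies in an interval of length $4r$. By
\eqref{spiral}, the left side is at least $\HH(K\cap\cB)-C\kappa^2rh(r)$.
Concavity also gives $r\leq h(r)/h(1)$. So $(u,K)$ has gauge $h$ in $B_1$
when $\kappa$ is small and $M$ is large. Finally,
$\gamma(s)/s-e^{i\vartheta(s)}\to0$ and $\vartheta(s)\to\infty$ as $s\to0$.
Thus $K$ has no tangent at $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{images}]
(i) If $\lambda=0$, Theorem~\ref{main} applies with $h=0$. Let $\lambda>0$.
Around any point, choose a circle that meets $K$ finitely often and on which
$|\nabla u|^2$ is integrable. Then $u$ is bounded on this circle, say by
$M\geq\|g\|_\infty$. Projecting $u$ onto $\{|y|\leq M\}\subset\R^N$ inside
the circle would lower $\mathcal M$ unless $|u|\leq M$ there. Competitors can
be projected in the same way. So $(u,K)$ is an almost minimizer of
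\eqref{energy} inside the circle, with gauge $4\pi\lambda M^2r$.

(ii) Here $|u|\leq\|g\|_\infty$, by the same projection. By the
Kellogg--Warschawski theorem \cite[Theorems~3.5 and 3.6]{Pom92}, a
neighbourhood in $\Omega$ of a given boundary point is the image of an upper
half-disc under a conformal map $f$. The map is $C^{1,\alpha}$ up to the real
axis, with $f'\neq0$, and $f(0)$ is the given point. Let $(u',K')$ be the even
reflection of $(u\circ f,f^{-1}(K))$. Put
$\phi(x,\tau)=|f'(x_1+i|x_2|)|\,|\tau|$.

A competitor for $(u',K')$ restricts to a competitor for the original problem
on each half-disc. Adding the two resulting inequalities shows that
$(u',K')$ is almost minimal, with a gauge $h(r)=C'r^\alpha$ for which
\eqref{phi} holds.

The set $K'$ may fail to be closed along the axis. This does not affect the
proof of Lemma~\ref{density}. Indeed, $u'$ is in $SBV$ with no jump on the
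axis, so it is $W^{1,2}$ on almost every circle that misses $K'$, and the
competitors used there are admissible on each half-disc. Hence $K'$ has
positive lower density at every point of its closure $\widehat K$. It has
density zero at $\HH$-almost every point outside $K'$, so
$\HH(\widehat K\setminus K')=0$. Theorem~\ref{main} thus applies to
$(u',\widehat K)$.

Suppose that $0\in\widehat K$. The reflection permutes the arcs issuing from
$0$. An arc mapped to itself would lie in the axis, where $\widehat K$ has
zero length. So $m=2$ and the two arcs are exchanged. Then
$\overline{\tau_1}=\tau_2=-\tau_1$, which means that $\tau_1$ is orthogonal
to the axis. Together with (i) and the compactness of $\overline K$, this
completes the proof.
\end{proof}

\end{document}
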